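\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{\bf Quadratic growth of waves in an ergoregion:\\
Friedman's instability need not be exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}
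\maketitle

\begin{abstract}
We study the wave equation on stationary, asymptotically flat spacetimes
that have an ergoregion but no horizon. Their instability was predicted by
Friedman and proved by Moschidis, and it has been expected to come from
exponentially growing modes. We show that this expectation can fail. We
construct a smooth stationary metric on $\R^{1+3}$, flat outside a
spatially compact set, with an ergoregion and no horizon, for which
(i) the energy of {\em every} finite-energy solution is $O(t^2)$,
(ii) the energy of every solution with negative Killing energy grows
{\em exactly} at this rate, and (iii) all derivatives of solutions with
smooth compactly supported data are polynomially bounded. The proof splits
the waves near the ergoregion according to their Krein signature and places
the whole negative part in the absolutely continuous spectrum. A second,
elementary example has a round ergosphere and no growing mode of finite
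energy.
\end{abstract}

\section{Introduction}

Small oscillations of a rotating system with finitely many degrees of
freedom obey an equation
\begin{equation}
\ddot{\bf u}+G\dot{\bf u}+L{\bf u}=0,\qquad {\bf u}\in\R^n,
\end{equation}
with $G$ skew-symmetric and $L$ symmetric. The energy
$|\dot{\bf u}|^2+(L{\bf u},{\bf u})$ is conserved, and its sign on an
invariant subspace is called the Krein signature. A mode of negative
signature gains amplitude when it loses energy, so damping makes it grow
exponentially. Negative signature remains tied to modes in infinite
dimensions, provided that the number of negative directions is finite.
Chugunova and Pelinovsky \cite{CP} used Pontryagin's theorem \cite{Pon} to
split such problems into sign-definite invariant subspaces. They found that
the absolutely continuous spectrum has positive signature and that
eigenvalues account for all negative directions.

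Our subject is the wave equation
\begin{equation}\label{wave}
\Box_g\phi=0
\end{equation}
on a stationary, asymptotically flat spacetime without a horizon. If the
stationary Killing field $T$ is spacelike on an open set, the ergoregion,
then the conserved energy $E_T$ is indefinite. Radiation to infinity plays
the role of damping. Friedman \cite{Fri} argued in 1978 that such
spacetimes are unstable, and exponentially growing modes have since been
computed, asymptotically or numerically, for many rotating stars
\cite{CS,YE,CPCC,Sie}. Moschidis \cite{M1} proved the instability without
any further symmetry, assuming a smooth ergosurface and a unique
continuation property. For each $C$ he obtained a solution whose positive
definite energy $E(t)$ is not $O(\log^Ct)$. In \cite[\S1.4.2]{M2} he points
out that this proof gives no exponentially growing mode, and that it is
reasonable to expect one in general.

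This article asks whether an ergoregion without a horizon always produces
exponential growth, and shows that it does not. We construct a spacetime of
this kind on which
\begin{equation}\label{main}
E(t)\le C(1+t)^2E(0)\quad\text{for all solutions},\qquad
\liminf_{t\to\infty}\frac{E(t)}{t^2}>0\quad\text{if }E_T<0 .
\end{equation}
To our knowledge, no upper bound better than exponential was previously
known for any spacetime subject to Friedman's instability.

The idea taken from \cite{CP} is to decide stability by finding the part of
the spectrum that carries the negative signature. An ergoregion supplies
infinitely many negative directions, and so the continuous spectrum is no
longer forced to be positive. We make the metric conformally flat near the
ergoregion, where the sign-definite invariant subspaces can then be written
down. The negative one has purely absolutely continuous spectrum, and its
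spectral density is exponentially small away from the ergoregion. We prove
that at every frequency the amplification caused by this subspace is too
weak to sustain a growing mode. Negative energy moves to short wavelengths
instead. A similar transfer, also linked to continuous spectrum, is known
for internal waves in fluids \cite{CdVSR}.

Section 2 fixes the class of spacetimes and constructs the metric.
Section 3 computes the Krein signature in the conformally flat problem.
The bounds \eqref{main} are stated and proved in Section 4
(Theorems \ref{upper} and \ref{lower}). Section 5 treats higher derivatives
and gives the second example (Theorem \ref{round}).

\section{Formalism}

We consider smooth Lorentzian metrics $g$ on $\R_t\times\R^3_z$, and write
$T=\partial_t$ and $r=|z|$. Three properties are required.
\begin{itemize}
\item[P1] The metric is independent of $t$, the slices
$\Sigma_t=\{t\}\times\R^3$ are spacelike, and $g$ equals
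$g_\flat=-dt^2+|dz|^2$ for $r\ge R$.
\item[P2] There is no horizon: every point is joined to $\{r>R\}$ by a
future-directed and by a past-directed causal curve.
\item[P3] The ergoregion $\{g(T,T)>0\}$ is not empty.
\end{itemize}
By P1, the slices are Cauchy surfaces, and \eqref{wave} generates a
strongly continuous group on $\dot H^1\times L^2$. In Sections 2--4 the
solutions are real. With $\nu$ the future unit normal and $Z$ a vector
field, put
\[
E(t)=\int_{\R^3}\left(|\partial_t\phi|^2+|\nabla\phi|^2\right)dz,\qquad
E_Z(t)=\int_{\Sigma_t}\mathbb T[\phi](Z,\nu),
\]
where $\mathbb T[\phi]=d\phi\otimes d\phi-\frac12g^{-1}(d\phi,d\phi)g$.
The Killing energy $E_T$ is conserved. By P3, it is negative for some data
supported in the ergoregion.

The construction starts from the Einstein cylinder $\cC=\R_\tau\times S^3$:
\[
S^3=\{(\zeta,w)\in\C\times\R^2:|\zeta|^2+|w|^2=1\},\qquad
g_c=-d\tau^2+|d\zeta|^2+|dw|^2,\qquad \varphi=\arg\zeta .
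\]
The metric $g_c$ is induced by the map ${\bf x}=(e^{i\tau},\zeta,w)$ into
the null cone of the form
\[
\jb{{\bf x},{\bf x}}=-|{\bf x}_0|^2+|{\bf x}_1|^2+|w|^2
=|w|^2-\Re(p_+\bar p_-),\qquad p_\pm={\bf x}_0\pm{\bf x}_1,
\]
on $\C^2\times\R^2\cong\R^6$. Linear isometries act conformally on the rays
of the cone. We define conformal Killing fields $T_0,N,N'$ on $\cC$ as the
generators of the groups
\[
T_0:\ p_\pm\mapsto e^{ib}p_\pm,\qquad
N:\ p_-\mapsto p_-+2ibp_+,\qquad
N':\ p_+\mapsto p_++2ibp_-\qquad(b\in\R),
\]
and put $A=[N,N']$. These fields are bounded, $T_0$ commutes with the other
three, and
\begin{equation}\label{algebra}
T_0=\partial_\tau+\partial_\varphi,\quad
N+N'=2(\partial_\tau-\partial_\varphi),\quad
[N,A]=8N,\quad [N',A]=-8N'.
\end{equation}
For a small parameter $\eps>0$, the stationary field will be
\begin{equation}
T=T_0-\eps N .
\end{equation}
Since $T\tau\ge\frac12$, the map $(t,z)\mapsto\exp(tT)(0,z)$ identifies
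$\R\times S^3$ with $\cC$. In these coordinates $T=\partial_t$, and the
level sets of $t$ are spacelike Cauchy surfaces.

The complement of the null geodesic $\{p_+=0\}$ is conformal to a plane
wave \cite{BN}. Define $\varrho>0$ and global coordinates
$(s,x,y)\in\R\times\R\times\R^2$ on it by
\[
p_+=\varrho e^{is},\quad |s-\tau|<\tfrac\pi2,\qquad y=w/\varrho,\qquad
p_-/p_+=|y|^2-2i(x+\eps s).
\]
Substitution gives $T=\partial_s$, $N=-\partial_x$, and
\begin{equation}\label{pw}
g_p:=\varrho^{-2}g_c=-(|y|^2-2\eps)\,ds^2+2\,ds\,dx+|dy|^2,\qquad
\varrho=\frac{2}{\big|1+|y|^2-2i(x+\eps s)\big|}.
\end{equation}
The metric $g_p$ has zero scalar curvature. The functions $x$, $y$ and
$\delta=s-t$ depend only on $z$, with $|\delta|<\pi/2$, and
$z\mapsto(x,y)$ is a diffeomorphism of $S^3\setminus\{(-1,0)\}$ onto
$\R^3$. We shall use the nested solid tori
\[
U_j=\{(\zeta,w)\in S^3:|w|<j/10\},\qquad j=1,\dots,8,
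\]
and the point $o=(0,(1,0))\in S^3$ outside them. Products $\R\times U_j$
refer to the coordinates $(t,z)$.

\begin{Proposition}\label{factor}
For small $\eps\ge0$ there is a positive analytic function $\Omega$ on
$\R\times U_8$, depending smoothly on $\eps$, such that
$(\Box_c-1)\Omega=0$ and the metric $\Omega^2g_c$ is independent of $t$.
\end{Proposition}

\begin{proof}
We take the Li\'enard--Wiechert potential of an orbit of $T$. Let
${\bf a}(b)$ be the orbit of the null vector $(1,o)$ under the linear group
generated by $T$. For $\eps=\tau=0$, the function
$\jb{{\bf x},{\bf a}(b)}=w_1-\cos b$ has a zero with positive derivative at
$b=\arccos w_1$. For small $\eps$ this zero persists as a function $b(z)$
on $\overline U_8$. By invariance of the form, $b=b(z)+t$ is such a zero at
the point $(t,z)$. Put $\Omega=\jb{{\bf x},{\bf a}'(b)}^{-1}$. The value of
$\Omega{\bf x}$ at $(t,z)$ is the image of its value at $(0,z)$ under a
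linear isometry depending only on $t$. Hence the metric $\Omega^2g_c$
induced by $\Omega{\bf x}$ is independent of $t$.

The curve ${\bf a}$ extends to an entire null curve in $\C^6$. Locally
$\Omega=(2\pi i)^{-1}\oint l^{-1}db$, where $l=\jb{{\bf x},{\bf a}(b)}$.
Write $l=l_1(\tau)+l_2(\zeta,w)$. Then $\Box_cl=l_1-3l_2$, and
$g_c^{-1}(dl,dl)=l_1^2-l_2^2$ because ${\bf a}(b)$ is null. Therefore
$\Box_cl^{-1}=l^{-1}$, and the same equation holds for $\Omega$.
\end{proof}

Identify $S^3\setminus\{o\}$ with $\R^3$ by stereographic projection, and
fix $R$ with $U_8\subset\{r<R\}$. Choose $\theta\in C_c^\infty(U_7)$ with
$0\le\theta\le1$ and $\theta=1$ on $U_6$. Our metric is
\begin{equation}\label{metric}
g=\theta(z)\,\Omega^2g_c+(1-\theta(z))\,g_\flat .
\end{equation}
It depends smoothly on $\eps\ge0$. On $\R\times U_6$, conformal covariance
gives
\begin{equation}\label{cov}
\Box_gf=\Omega^{-3}(\Box_c-1)(\Omega f)=\varkappa^{-3}\Box_p(\varkappa f),
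\qquad \varkappa=\Omega\varrho ,
\end{equation}
where the last expression is used for $p_+\ne0$. The factor $\varkappa$
depends only on $z$.

\begin{Proposition}
For small $\eps>0$, the metric \eqref{metric} satisfies P1--P3. Its
ergoregion is
\[
\{(\zeta,w)\in S^3:|w|^2<2\eps|1+\zeta|^2\},
\]
and $T$ is timelike outside $U_1$, uniformly in $\eps$.
\end{Proposition}

\begin{proof}
By \eqref{pw}, $g_c(T,T)=2\eps|1+\zeta|^2-|w|^2$ at $t=0$. A symmetric form
that is positive on the slices and negative on $T$ is Lorentzian, and both
conditions are convex. This proves everything except P2.

From any point of $\{0\}\times\overline U_1$, a null geodesic of $g_c$
reaches $|w|=0.3$ in time less than one, in either time direction. For
small $\eps$ it stays in $\R\times U_4$ and ends outside $\R\times U_2$.
The set $\R^3\setminus\overline U_1$ is connected and $T$ is timelike
there, so a slowly moving observer can continue to $\{r>R\}$.
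\end{proof}

From now on $\eps>0$ is sufficiently small. Positive constants $C,c$ do not
depend on $\eps$, on the solution, or on the frequency, and
$\jb\omega=1+|\omega|$. In proofs we take smooth compactly supported data,
which are dense in $\dot H^1\times L^2$.

\section{Krein signature in the conformally flat problem}

By a {\em free wave} we mean a real solution of $(\Box_c-1)\Psi=0$ on
$\cC$. A conformal Killing field $Z$ acts on free waves by
$\hat Z=Z+\frac14\operatorname{div}Z$. This action respects commutators and
is skew for the conserved, conformally invariant form
\[
W(\Psi,\Psi')=\int_{S^3}(\partial_\tau\Psi\,\Psi'-\Psi\,\partial_\tau\Psi').
\]
The corresponding charge is $Q_Z(\Psi)=\frac12W(\Psi,\hat Z\Psi)$.
Integration by parts gives
\begin{equation}\label{charge}
Q_Z(\Psi)=\int_{\tau=0}\left(\mathbb T[\Psi](Z,\partial_\tau)
+\alpha_Z\Psi\,\partial_\tau\Psi+\beta_Z\Psi^2\right)
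\end{equation}
with smooth functions $\alpha_Z,\beta_Z$. In particular,
$2Q_{\partial_\tau}$ is the squared $H^1\times L^2$ norm of the data, and
\begin{equation}\label{QT0}
2Q_{T_0}(\Psi)=\int_{S^3}\left(|T_0\Psi|^2+|\nabla\Psi|^2
-|\partial_\varphi\Psi|^2+\Psi^2\right)\ge0 .
\end{equation}
In the same way $Q_{N+N'}\ge0$. Conjugation by the flow of $A$ gives
$bQ_N+b^{-1}Q_{N'}\ge0$ for all $b>0$, so $Q_N\ge0$. Thus the indefinite
energy $Q_T=Q_{T_0}-\eps Q_N$ is a difference of two non-negative forms,
both invariant under the flow of $T$.

\subsection{Evolution of the charges}

Fix $\chi\in C_c^\infty(U_4)$ with $0\le\chi\le1$ and $\chi=1$ on $U_3$.
The field
\[
X=T+\eps\chi N
\]
is uniformly timelike outside $U_1$ and equals $T_0$ on $U_3$. There the
density of $E_X$ at $t=0$ is
$\frac12\Omega^2(|T_0\phi|^2+|\nabla\phi|^2-|\partial_\varphi\phi|^2)$,
which controls $T_0\phi$ and the derivatives along the discs
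$\varphi={\rm const}$. Hardy's inequality outside $U_1$ and Poincar\'e's
inequality on these discs give
\begin{equation}\label{coercive}
\int_{\R^3\setminus U_1}\left(|\partial_t\phi|^2+|\nabla\phi|^2\right)
+\int_{U_4}\left(|T_0\phi|^2+\phi^2\right)\le CE_X .
\end{equation}
In particular,
\[
E_{\rm loc}:=\int_{U_4\setminus U_3}
\left(|\partial_t\phi|^2+|\nabla\phi|^2+\phi^2\right)\le CE_X .
\]
Given a solution $\phi$ of \eqref{wave}, extend $\Psi=\Omega\chi\phi$ by
zero to $\cC$. Let $\Psi_t$ be the free wave with the same Cauchy data at
time $t$. Let $q_Z(t)$ be the number $Q_Z(\Psi_0)$ computed for the
translated solution $\phi(\cdot+t)$. For $Z=T_0$ and $Z=N$, invariance
under $T$ gives $q_Z(t)=Q_Z(\Psi_t)$.

\begin{Lemma}\label{charges}
Every solution satisfies
\begin{gather}
q_{T_0}\le CE_X,\qquad |\eps q_N-E_X+E_T|\le\tfrac12E_X,\label{compare}\\
|\dot q_N|+|\dot q_A-8\eps q_N|+|\dot q_{N'}-\eps q_A|\le CE_{\rm loc}.
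\label{ode}
\end{gather}
\end{Lemma}

\begin{proof}
It suffices to work at $t=0$. By \eqref{charge}, the difference
$q_Z-E_{\chi Z}$ is a sum of terms bounded by $CE_{\rm loc}$ and of
integrals of $\phi^2$ and $\phi\,\partial\phi$ with smooth coefficients
supported in $U_4$. In the latter, write
$\partial_\tau=T_0-\partial_\varphi$ and integrate the tangential
derivatives of $\phi^2$ by parts. Then \eqref{coercive} gives
$|q_Z-E_{\chi Z}|\le CE_X$. This implies \eqref{compare}, because
$E_{\chi T_0}\le CE_X$ and $\eps E_{\chi N}=E_X-E_T$.

Along the flow of $T$, the charge $Q_Z$ of a free wave has derivative
$Q_{[Z,T]}=\eps Q_{[N,Z]}$ for $Z=N,A,N'$. The source
$(1-\Box_c)\Psi=-\Omega^3[\Box_g,\chi]\phi$ adds to $\dot q_Z$ the term
$\int_{S^3}(T\tau)\,\hat Z\Psi\,(1-\Box_c)\Psi$, which is
$O(E_{\rm loc})$. With \eqref{algebra}, this is \eqref{ode}.
\end{proof}

\begin{Corollary}\label{reduction}
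For $t\ge0$ we have $E_X(t)\le Ce^{C\eps t}E(0)$ and
\begin{equation}\label{convolution}
E(t)\le C(1+t)^2E(0)+C\int_0^t(1+t-t')E_X(t')\,dt' .
\end{equation}
\end{Corollary}

\begin{proof}
All the charges satisfy $|q_Z|\le CE$. Lemma \ref{charges} gives
$E_X\le2E_T+2\eps q_N$ and $|\dot q_N|\le CE_X$, so the first bound is
Gronwall's inequality. By \eqref{algebra} and \eqref{coercive},
\[
E\le C(E_X+q_{\partial_\tau})\le C(E(0)+q_N+q_{N'}).
\]
Now integrate the inequalities $|\dot q_N|\le CE_X$,
$|\dot q_A|\le C(E_X+E(0))$ and $|\dot q_{N'}|\le|q_A|+CE_X$ in turn.
\end{proof}

\subsection{The absolutely continuous spectrum}

Let $\cF$ be the Fourier transform in $x$. By \eqref{pw}, it takes
$-\Box_p$ to
\[
-2i\xi\partial_s-2\eps\xi^2+(-\Delta_y+\xi^2|y|^2).
\]
The oscillator in brackets has eigenvalues $2n|\xi|$, $n\ge1$. Its
eigenprojections $\Pi_n(\xi)$ have rank $n$ and kernels
$|\xi|\pi_n(|\xi|^{1/2}y,|\xi|^{1/2}y')$. The resulting frequencies in $s$
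are
\[
\lambda_n(\xi)=n\sgn\xi-\eps\xi .
\]
Fix a set $\cK=\{|x|\le b_0,\ b_0^{-1}\le|y|\le b_0\}$ whose interior
contains $S^3\setminus U_1$ for all small $\eps\ge0$. Let $e_n(\xi)$ be the
non-negative operator on $L^2(\cK)$ with kernel
\[
(4\pi)^{-1}e^{i\xi(x-x')}\pi_n(|\xi|^{1/2}y,|\xi|^{1/2}y'),
\]
so that $(e_n(\xi)f,f)=\|\Pi_n(\xi)\cF f(\xi)\|^2/(4\pi|\xi|)$. Then
\begin{equation}\label{density}
\|e_n(\xi)\|+\|\partial_\xi e_n(\xi)\|\le
\begin{cases}Cn^C,&\xi\ne0,\\ Ce^{-c|\xi|},&|\xi|\ge Cn .\end{cases}
\end{equation}
Indeed, the normalized Hermite functions of level $n$ and their first two
derivatives are bounded by $Cn^C$. By Cauchy's estimate for their
generating function, they are also bounded by $Ce^{Cn-|y|^2/4}$. The
derivative in $\xi$ stays bounded near $\xi=0$ because
$\pi_n(-y,-y')=\pi_n(y,y')$. Note that the range of $e_n(0)$ consists of
constant functions.

For $\Im\omega>0$ we define, as sesquilinear forms on $L^2(\cK)$,
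\begin{equation}\label{resolvent}
\cR(\omega)=\sum_n\int_\R
\frac{\sgn\xi\;e_n(\xi)}{\lambda_n(\xi)-\omega}\,d\xi,\qquad
\cR_0=\sum_n\int_\R\frac{e_n(\xi)}n\,d\xi .
\end{equation}

\begin{Lemma}\label{lap}
The forms \eqref{resolvent} converge absolutely and are bounded. Moreover:
\begin{itemize}
\item[(i)] $\cR(\omega)f$ is the sum of a function of norm at most
$C\eps^{-1}\jb\omega^C\|f\|$ and a constant of modulus at most
$C(\Im\omega)^{-1}\jb\omega^C\|f\|$.
\item[(ii)] $\|\cR(\omega)\|\le C$ for $|\omega|\le\frac14$, and
$\cR(\omega)\to\cR_0$ weakly as $(\eps,\omega)\to0$.
\end{itemize}
\end{Lemma}

\begin{proof}
The part $|\xi|\ge1$ of $\cR_0$ is bounded by Plancherel's theorem. For
$|\xi|<1$, splitting the sum at $n=m$ gives
\[
\sum_nn^{-1}(e_n(\xi)f,f)\le C\left(m^C+(m|\xi|)^{-1}\right)\|f\|^2 .
\]
This is integrable if $m$ is a small positive power of $1/|\xi|$. Hence
$\cR_0$ is bounded.

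We shall use the bound $|\int h(\xi)(\xi-\mu)^{-1}d\xi|\le C\|h\|_{H^1(\R)}$
for $\mu\notin\R$. It holds because the Fourier transform of
$(\xi-\mu)^{-1}$ is uniformly bounded. We apply it to matrix elements, on
each half-line separately. Let $0\le\kappa\le1$ be smooth, equal to $1$ on
$[0,\frac14]$ and to $0$ on $[\frac12,\infty)$.

For $n\ge4|\omega|$, split the integrand by means of
$\kappa(\eps|\xi|/n)$. On the support of this factor,
$|\lambda_n-\omega|\ge n/4$. These parts therefore add up to an operator of
norm at most $4\|\cR_0\|$. It tends weakly to $\cR_0$ as
$(\eps,\omega)\to0$, by dominated convergence. In the complementary parts
$|\xi|\ge n/(4\eps)$, and by \eqref{density} the numerator has $H^1$ norm
$O(e^{-cn/\eps})$. Their sum is $O(\eps^{-1}e^{-c/\eps})$. This proves
(ii).

For $n<4|\omega|$, subtract $\kappa(|\xi|)e_n(0)$ from $e_n(\xi)$. The
subtracted terms produce the constant in (i). The remainder vanishes at
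$\xi=0$, and its restriction to either half-line has $H^1(\R)$ norm at most
$Cn^C$. It contributes $O(\eps^{-1}n^C)$.
\end{proof}

Let $G\in L^2(\R_s\times\cK)$ be real and compactly supported, and put
$\tilde G(\omega)=\int e^{i\omega s}G\,ds$. Let $\cS_{\rm ret}G$ be the
retarded solution of $(1-\Box_c)\Psi=\varrho^{-3}G$ on the whole cylinder,
and let $\cS G$ be the free wave that agrees with it at late times. By
Green's formula,
\begin{equation}\label{green}
W(\cS G,\Psi')=\int G\,\varrho\Psi'\,ds\,dx\,dy
\quad\text{for every free wave }\Psi' .
\end{equation}

\begin{Lemma}\label{signature}
Put $m_n(\xi)=\big(e_n(\xi)\tilde G(\lambda_n(\xi)),
\tilde G(\lambda_n(\xi))\big)\ge0$. Then
\begin{equation}\label{parseval}
Q_{T_0}(\cS G)=\frac12\sum_n\int n\,m_n(\xi)\,d\xi,\qquad
Q_N(\cS G)=\frac12\sum_n\int|\xi|\,m_n(\xi)\,d\xi .
\end{equation}
The function $\psi=\varrho\,\cS_{\rm ret}G$ satisfies
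$\tilde\psi(\omega)=\cR(\omega)\tilde G(\omega)$ on $\cK$ for
$\Im\omega=\gamma>0$. The last identity also holds if $G$ vanishes for
large negative $s$ and $e^{-\gamma s}G\in L^2(\R\times\cK)$.
\end{Lemma}

\begin{proof}
First let $G$ be smooth. Free waves are periodic in $\tau$, so
$\cS_{\rm ret}G$ is bounded. By \eqref{pw}, $\psi$ is then bounded in
$L^2_x$, uniformly in $(s,y)$. It vanishes for large negative $s$ and
solves $-\Box_p\psi=G$. Thus $\cF\psi$ is a function, tempered in $y$ for
almost every $\xi$. Solving the equations for its Hermite coefficients, we
find
\[
\Pi_n(\xi)\cF\psi(s,\xi)=\frac{i}{2\xi}\int_{-\infty}^s
e^{-i\lambda_n(\xi)(s-s')}\,\Pi_n(\xi)\cF G(s',\xi)\,ds' .
\]
Transforming in $s$ gives $\tilde\psi=\cR\tilde G$.

The same formula with the integral over $\R$ describes $\varrho\,\cS G$.
The Killing fields $T_0$ and $N$ of $g_p$ act on it as multiplication by
$-in\sgn\xi$ and $-i\xi$. For these two fields, \eqref{green} gives
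$Q_Z(\cS G)=\frac12\int G\,Z(\varrho\,\cS G)$. Now \eqref{parseval} follows
from Plancherel's theorem.

General $G$ are reached by approximation. Here we use the energy estimate
on $\cC$ and the polynomial bound for $\cR(\omega)$ on the line
$\Im\omega=\gamma$.
\end{proof}

\begin{Remark}
By \eqref{parseval}, $Q_T=\frac12\sum_n\int(n-\eps|\xi|)m_n\,d\xi$. The
sets $|\xi|<n/\eps$ and $|\xi|>n/\eps$ define invariant subspaces of
positive and negative signature. Both have absolutely continuous spectrum,
since $\lambda_n'=-\eps$. For a form with finitely many negative directions
this is impossible \cite[\S4.1]{CP}.
\end{Remark}

\begin{Corollary}\label{smoothing}
There is an integer $k_0\ge2$ such that every free wave satisfies
\[
\|\varrho\Psi'\|^2_{H^{-k_0}(\R;L^2(\cK))}
\le C\eps^{-1}Q_{\partial_\tau}(\Psi').
\]
\end{Corollary}

\begin{proof}
Writing $\partial_\tau\Psi=T_0\Psi-\partial_\varphi\Psi$, integrating by
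parts and using \eqref{QT0}, we get
$|W(\Psi,\Psi')|^2\le CQ_{T_0}(\Psi)Q_{\partial_\tau}(\Psi')$. In the first
formula \eqref{parseval}, take $\lambda=\lambda_n(\xi)$ as the variable of
integration on each half-line. If $n>2|\lambda|$, then $|\xi|\ge n/(2\eps)$.
Hence \eqref{density} gives
\[
Q_{T_0}(\cS G)\le C\eps^{-1}\int\jb\lambda^{2k_0}
\|\tilde G(\lambda)\|^2d\lambda .
\]
The claim follows from \eqref{green} by duality.
\end{proof}

\section{Bounds on solutions of the wave equation}

Let $\gamma_*$ be the infimum of the numbers $\gamma>0$ for which
$E(t)\le C_\gamma e^{2\gamma t}E(0)$ holds for all solutions and all
$t\ge0$. By Corollary \ref{reduction}, $\gamma_*\le C\eps$. We shall prove
that $\gamma_*=0$. In this section
\[
\omega=\sigma+i\gamma,\qquad\gamma_*<\gamma\le1,\qquad
\hat f(\omega)=\int_0^\infty e^{i\omega t}f\,dt,\qquad u=\hat\phi(\omega).
\]

\subsection{A lower bound on the radiated energy}

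Put $F=-\varkappa^3[\Box_g,\chi]\phi$ for $t>0$ and $F=0$ for $t<0$. By
\eqref{cov}, $\Psi=\Psi_0+\cS_{\rm ret}F$ for $t\ge0$. Lemma
\ref{signature} gives
\begin{equation}\label{inner}
\varkappa\chi u=\widehat{\varrho\Psi_0}
+e^{-i\omega\delta}\cR(\omega)e^{i\omega\delta}\hat F
\qquad\text{on }S^3\setminus U_1 .
\end{equation}
Let $\phi_\flat$ be the Minkowski wave with the same initial data as
$\phi$, and let $v=u-\hat\phi_\flat$. For $r>R$, the function $v$ is square
integrable and solves $(\Delta+\omega^2)v=0$. Let $\chi_\infty$ be a smooth
cutoff, equal to $0$ for $r<R+1$ and to $1$ for $r>R+2$. Then
\begin{equation}\label{outer}
\chi_\infty v=-\frac{e^{i\omega r}}{4\pi r}*[\Delta,\chi_\infty]v .
\end{equation}
We use three connected domains,
\[
S=\{R+1<r<R+2\},\qquad O=\{r<R+4\}\setminus\overline U_2,\qquad
O'=\{r<R+5\}\setminus\overline U_1,
\]
and write $\|\cdot\|_B$ for the norm in $L^2(B)$. The radiated energy and
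the initial data are measured by
\[
J(\omega)=\gamma^{1/2}\|\omega v\|_{\{r>R\}},\qquad
D(\omega)=\jb\omega E(0)^{1/2}
+\|\widehat{\varrho\Psi_0}\|_{S^3\setminus U_1}
+\|\hat\phi_\flat\|_{\{r<R+5\}} .
\]
The operator $P(\omega)=-e^{i\omega t}\Box_ge^{-i\omega t}$ is elliptic on
$\overline{O'}$, because $T$ is timelike there, and
$\|P(\omega)u\|_{O'}\le CD$. The interior elliptic estimate gives
\begin{equation}\label{caccioppoli}
\|\hat F\|+\|u\|_{H^1(U_4\setminus U_3)}\le C(\jb\omega\|u\|_O+D).
\end{equation}
The quantity to be estimated is the finite number
\[
I=\gamma\int_0^\infty e^{-2\gamma t}E_X(t)\,dt .
\]

\begin{Lemma}\label{integrals}
We have $\int J^2d\sigma\le C(I+E(0))$ and
$\int\jb\sigma^{-2k_0}D^2d\sigma\le C\eps^{-1}E(0)$.
\end{Lemma}

\begin{proof}
The function $-i\omega v$ is the transform of
$\partial_t(\phi-\phi_\flat)$. So the first bound follows from Plancherel's
theorem and \eqref{coercive}. The term $\hat\phi_\flat$ in $D$ is
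controlled by the Morawetz estimate in Minkowski space,
$\int_0^\infty\|\phi_\flat\|^2_{\{r<R+5\}}dt\le CE(0)$. For the term
$\widehat{\varrho\Psi_0}$, split $1_{t>0}e^{-\gamma t}$ into a function
with uniformly bounded derivatives and a bounded function supported in
$[0,1]$. Corollary \ref{smoothing} applies to the first part, and the
energy estimate on $\cC$ to the second.
\end{proof}

\begin{Lemma}\label{low}
There is $\omega_0>0$, independent of $\eps$, such that $\|u\|_O\le CD$
for $|\omega|\le\omega_0$.
\end{Lemma}

\begin{proof}
Otherwise there are sequences $\eps_j\to0$, $\omega_j\to0$ and solutions
with $\|u_j\|_O=1$ and $D_j\to0$. By \eqref{inner}--\eqref{caccioppoli} and
Lemma \ref{lap}(ii), the $u_j$ are bounded in $L^2(O')$. By ellipticity, a
subsequence converges in $H^1_{\rm loc}(O')$ to a function $u$ with
$\|u\|_O=1$ and $P_0u=0$. Here $P_0$ is $P(0)$ for $\eps=0$, and all
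geometric objects in the rest of the proof refer to $\eps=0$.

By \eqref{outer}, $u$ extends to $r>R$ as a harmonic function with
$u=O(r^{-1})$ and $\nabla u=O(r^{-2})$. By \eqref{inner} and Lemma
\ref{lap}(ii),
\[
\varkappa\chi u=\cR_0F_0\quad\text{on }S^3\setminus U_1,\qquad
F_0=\varkappa^3[P_0,\chi]u .
\]
These equations have real coefficients, so we may take $u$ real and
non-zero. Write $|df|^2=g^{ij}\partial_if\partial_jf$ and
$d\mu=|\det g|^{1/2}dz$. This quadratic form is non-negative everywhere,
since $T$ is causal for $\eps=0$, and it is definite outside $U_1$.

The Fourier--Hermite expansion diagonalizes the form
\[
a(\psi)=\int_{\R^3}\left(|y|^2\psi_x^2+|\nabla_y\psi|^2\right)dx\,dy,
\]
with weights $2n|\xi|$. Since $\cR_0$ is bounded, $a$ controls the norm of
$L^2(\cK)$, and hence that of $H^1(\cK)$. Also, $\cR_0F_0$ is the
restriction to $\cK$ of the element $\psi_0$ that represents the functional
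$(F_0,\cdot)$ in the completion of $C_c^\infty(\R^3_{x,y})$ under $a$.

Choose test functions $\psi_k\to\psi_0$ in this completion. Since $\psi_0$
vanishes outside $U_4$, a fixed cutoff allows us to take them supported in
$U_5$. By \eqref{cov}, $a(\psi_k)=\int|d(\psi_k/\varkappa)|^2d\mu$. Dropping
the integral over $U_2$ and passing to the limit gives
\[
\int_{\R^3\setminus U_2}|d(\chi u)|^2d\mu\le a(\psi_0)
=\int\chi u\,[P_0,\chi]u\,d\mu=\int|d\chi|^2u^2d\mu .
\]
Add the identity obtained by testing $P_0u=0$ against $(1-\chi^2)u$. The
result is $\int_{\R^3\setminus U_2}|du|^2d\mu\le0$. Since $u$ decays at
infinity, it vanishes on $O$, which is a contradiction.
\end{proof}

\begin{Lemma}\label{observe}
For all $\sigma\in\R$,
\begin{equation}
\|u\|_O\le\exp\left(C\jb\omega\log^2\eps\right)(J+D).
\end{equation}
\end{Lemma}

\begin{proof}
By Lemma \ref{low}, we may assume $|\omega|\ge\omega_0$. Put
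$M=\jb\omega\log(1/\eps)$. We prove three inequalities, the last two for
all $k,L\ge C\jb\omega$:
\begin{align}
\|u\|_{O'}&\le e^{CM}(\|u\|_O+D),\label{one}\\
\|u\|_O&\le e^{Ck}(\|u\|_S+D)+e^{-ck}\|u\|_{O'},\label{two}\\
\|u\|_S&\le e^{CL^2/\jb\omega}J+e^{-cL}\|u\|_O+CD.\label{three}
\end{align}
The lemma follows by taking $k$ to be a large fixed multiple of $M$, and
$L$ a large fixed multiple of $k$.

{\em Proof of \eqref{one}.} The outer part of $O'\setminus O$ is controlled
by \eqref{outer}. On $U_3\setminus U_1$, formulas \eqref{inner},
\eqref{caccioppoli} and Lemma \ref{lap}(i) give
\[
\varkappa u=c_0e^{-i\omega\delta}+u',\qquad
\|u'\|\le C\eps^{-1}\jb\omega^C(\|u\|_O+D),
\]
with some $c_0\in\C$. The modulus of $e^{-i\omega\delta}$ lies between
$e^{-2}$ and $e^2$. Restricting the identity to
$U_3\setminus\overline U_2\subset O$, we obtain
$|c_0|\le C(\|u\|_O+\|u'\|)$, and \eqref{one} follows.

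{\em Proof of \eqref{two}.} Fix a ball $B\Subset S$. There is a smooth
function $\beta$, positive in $O'$ and zero on $\partial O'$, whose
critical points all lie in $B$ \cite[Lemma 1.1]{FI}. Let
$\Phi=e^{\lambda\beta}$. With semiclassical parameter $1/k$, the operator
$k^{-2}e^{k\Phi}P(\omega)e^{-k\Phi}$ has principal symbol
\[
p=g^{-1}\left(\eta+i\,d\Phi-\tfrac\sigma kdt,\
\eta+i\,d\Phi-\tfrac\sigma kdt\right),\qquad\eta\in T_z^*\R^3 .
\]
For $\eps=\sigma/k=0$ and large fixed $\lambda$, the standard
convexification for elliptic operators \cite[\S3]{LL} gives
\[
C|p|^2+\{\Re p,\Im p\}\ge c\jb\eta^4\qquad\text{over }
\overline{O'}\setminus B .
\]
This inequality persists when $\eps$ and $|\sigma|/k$ are small. As in
\cite{LL}, G{\aa}rding's inequality then gives the Carleman estimate
\[
k^{3/2}\|e^{k\Phi}f\|\le C\|e^{k\Phi}P(\omega)f\|,\qquad
f\in C_c^\infty(O'\setminus\overline B),\quad k\ge C\jb\omega .
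\]
Apply it to $u$ times a cutoff that equals $1$ on $O\setminus S$ and whose
gradient is compactly supported in
$S\cup\{0<\beta<\frac12\min_{\overline O}\beta\}$. Bounding the commutator
by interior elliptic estimates gives \eqref{two}.

{\em Proof of \eqref{three}.} Expand $rv$ in spherical harmonics. A
coefficient $f$ of degree $\ell$ is a decaying solution of
$f''=(\ell(\ell+1)r^{-2}-\omega^2)f$. If $\ell>L$, then
$(|f|^2)''\ge cL^2|f|^2$ on $[R,R+3]$. Comparison with exponentials gives
\[
\int_{R+1}^{R+2}|f|^2dr\le e^{-cL}\int_R^{R+3}|f|^2dr .
\]
If $\ell\le L$, we use the Hankel function formula
\[
f=c_1e^{i\omega r}h(r),\qquad
h(r)=\sum_{j=0}^\ell\frac{(\ell+j)!}{j!\,(\ell-j)!}
\left(\frac i{2\omega r}\right)^j,\qquad
|h-1|\le e^{2L^2/(|\omega|r)}-1 .
\]
Thus $|h|\ge\frac12$ for $r\ge r_1=R+6L^2/|\omega|$, and
$\gamma\int_{r_1}^\infty|f|^2dr\ge\frac18|c_1|^2e^{-2r_1}$. On
$[R+1,R+2]$ we have $|f|\le|c_1|e^{CL^2/|\omega|}$. Summing over the
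harmonics and using $|\omega|\ge\omega_0$ proves \eqref{three}.
\end{proof}

\begin{Remark}
The combination of a Carleman estimate with bounds on outgoing waves goes
back to Burq \cite{Burq}, and Carleman estimates outside an ergoregion are
central to \cite{M1}. By themselves they leave an error term on the side of
the ergoregion. Here Lemma \ref{lap} removes that term, at a cost that is
only polynomial in $1/\eps$.
\end{Remark}

\subsection{Growth of the energy}

\begin{Theorem}\label{upper}
Let $g$ be the metric \eqref{metric} with $\eps>0$ sufficiently small, so
that P1--P3 hold. Every finite-energy solution of $\Box_g\phi=0$ satisfies
\begin{equation}\label{upperbound}
E(t)\le C(1+t)^2E(0),\qquad \int_0^tE_X(t')\,dt'\le C(1+t)E(0),
\qquad t\ge0 .
\end{equation}
In particular, there is no non-zero finite-energy solution
$e^{-i\omega t}u(z)$ with $\Im\omega>0$.
\end{Theorem}

\begin{proof}
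Let $F_t$ be the source $F$ cut off to the time interval $(0,t)$. By
Duhamel's principle, $\Psi_t=\Psi_0+\cS F_t$. Put $\Lambda=\eps^{-1/2}$ and
split the second integral in \eqref{parseval} at $|\xi|=\Lambda n$. The
region $|\xi|>\Lambda n$ contains the whole subspace of negative signature,
and \eqref{density} applies there. We obtain
\[
Q_N(\cS F_t)\le\Lambda Q_{T_0}(\cS F_t)+C\,b(t),\qquad
b(t)=\sum_n\int_{|\xi|>\Lambda n}e^{-c|\xi|}
\Big\|\int_0^te^{i\lambda_n(\xi)t'}F(t')\,dt'\Big\|^2d\xi .
\]
The forms $Q_N$ and $Q_{T_0}$ are non-negative, so their square roots obey
the triangle inequality. With \eqref{compare}, this gives
\[
E_X(t)\le2E_T+2\eps q_N(t)\le CE(0)+C\eps\Lambda E_X(t)+C\eps\,b(t).
\]
Since $\eps\Lambda$ is small,
\begin{equation}\label{key}
E_X(t)\le CE(0)+C\eps\,b(t).
\end{equation}

By Plancherel's theorem,
\[
\eps\gamma\int_0^\infty e^{-2\gamma t}b\,dt
=\frac1{2\pi}\int B(\sigma)\|\hat F(\omega)\|^2d\sigma,\qquad
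B(\sigma)=\sum_n\int_{|\xi|>\Lambda n}
\frac{\eps\gamma\,e^{-c|\xi|}\,d\xi}{(\sigma-\lambda_n(\xi))^2+\gamma^2}.
\]
Where $\Lambda n<|\xi|\le\Lambda|\sigma|/4$, we have $|\sigma|>4$ and
$|\lambda_n|\le2|\xi|/\Lambda\le|\sigma|/2$. This region contributes at
most $C\eps\gamma$ to $B$. Elsewhere $|\xi|>\Lambda\max(n,|\sigma|/4)$, and
we use the absolute continuity of the spectrum. As $\lambda_n'=-\eps$, the
integral of $\eps\gamma/((\sigma-\lambda_n)^2+\gamma^2)$ over either
half-line is at most $\pi$, for every $\gamma$. Therefore
\[
B(\sigma)\le C\eps\gamma+Ce^{-c\Lambda\jb\sigma}.
\]
We have $\gamma\int\|\hat F\|^2d\sigma\le CI$. Combining this with
\eqref{key}, \eqref{caccioppoli} and Lemma \ref{observe}, we find
\[
I\le CE(0)+C\eps I
+C\int\exp\left(-(c\eps^{-1/2}-C\log^2\eps)\jb\sigma\right)
(J^2+D^2)\,d\sigma .
\]
For small $\eps$ the exponential is at most $\eps\jb\sigma^{-2k_0}$. Lemma
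\ref{integrals} now gives $I\le CE(0)+C\eps I$. Hence
\begin{equation}\label{abel}
\gamma\int_0^\infty e^{-2\gamma t}E_X(t)\,dt\le CE(0),\qquad
\gamma_*<\gamma\le1,
\end{equation}
with $C$ independent of $\gamma$. By density and Fatou's lemma, this holds
for all finite-energy data.

Suppose that $\gamma_*>0$. By monotone convergence, \eqref{abel} holds at
$\gamma=\gamma_*$. Then \eqref{convolution} gives
$\int_0^\infty e^{-2\gamma_*t}E(t)\,dt<\infty$ for every solution. The
Datko--Pazy theorem \cite[Chapter 4, Theorem 4.1]{Pazy} states that a
strongly continuous semigroup whose orbits are all square integrable decays
exponentially in norm. Applied to the evolution multiplied by
$e^{-\gamma_*t}$, it contradicts the definition of $\gamma_*$.

Thus $\gamma_*=0$. Taking $\gamma=1/(1+t)$ in \eqref{abel} gives the second
bound in \eqref{upperbound}, and \eqref{convolution} gives the first.
\end{proof}

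\begin{Theorem}\label{lower}
For the same metric, every finite-energy solution with $E_T<0$ satisfies
\begin{equation}
\liminf_{t\to\infty}t^{-2}E(t)\ge c\,\eps\,|E_T| .
\end{equation}
\end{Theorem}

\begin{proof}
We first show that
\begin{equation}\label{mean}
\int_0^tE_{\rm loc}(t')\,dt'=o(t).
\end{equation}
By \eqref{upperbound} and density, it is enough to treat smooth compactly
supported data. This class is preserved by $\partial_t$. So it suffices to
prove that $\gamma\int\|u\|^2_{H^1}d\sigma\to0$ as $\gamma\to0$, with the
norm taken over $U_4\setminus U_3$.

Fix $\sigma_0\ge1$. By \eqref{caccioppoli}, \eqref{abel} and Lemmas
\ref{integrals} and \ref{observe}, the integral of $\|u\|_{H^1}^2$ over
$|\sigma|\le\sigma_0$ is bounded independently of $\gamma$. For
$|\sigma|>\sigma_0$, use $-i\omega u=\widehat{\partial_t\phi}+\phi(0)$ and
apply \eqref{abel} to $\partial_t\phi$. This gives
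\[
\gamma\int_{|\sigma|>\sigma_0}\|u\|^2_{H^1}d\sigma
\le C_\phi(\sigma_0^{-2}+\gamma).
\]
Letting $\gamma\to0$ and then $\sigma_0\to\infty$ proves \eqref{mean}.

By \eqref{compare}, $\eps q_N\ge|E_T|$ at all times. Integrating
\eqref{ode} twice and using \eqref{mean}, we obtain
\[
q_A(t)\ge8|E_T|\,t-o(t),\qquad q_{N'}(t)\ge4\eps|E_T|\,t^2-o(t^2).
\]
Since $q_{N'}\le CE$, the theorem follows.
\end{proof}

\begin{Remark}
Theorem \ref{lower} confirms Friedman's prediction for this spacetime:
every wave of negative energy grows without bound. The limiting metric with
$\eps=0$ has no ergoregion, but $T$ is null along a circle. This is an
evanescent ergosurface, of the kind studied by Keir \cite{Keir}.
\end{Remark}

\section{Applications}

We first show that exponential growth does not reappear in stronger norms.
We then use the indefinite energy directly to exclude growing modes for an
ergoregion with a smooth boundary.

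\subsection{Pointwise bounds}

\begin{Corollary}
For the metric of Theorem \ref{upper} and data in $C_c^\infty(\R^3)$, the
solution and each of its derivatives are bounded on $\Sigma_t$ by a
polynomial in $t\ge0$.
\end{Corollary}

\begin{proof}
Apply Theorem \ref{upper} to $\partial_t^j\phi$ for all $j$. Elliptic
regularity and Sobolev's inequality give the claim outside $U_2$, and hence
polynomial bounds for all derivatives of $[\Box_g,\chi]\phi$. The flow
$\exp(tT)$ comes from linear maps that, like their inverses, have norm
$O(1+|t|)$. Also $|\tau-t|\le\pi$. So polynomial bounds are preserved by
multiplication by $\Omega^{\pm1}$ and by the change between $(t,z)$ and the
static coordinates of $\cC$. The energy estimate on $\cC$, commuted with
the isometries of $g_c$, now gives polynomial bounds for all derivatives of
$\Psi=\Omega\chi\phi$.
\end{proof}

\subsection{A round ergosphere without growing modes}

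The ergoregion of \eqref{metric} is a solid torus pinched at one point,
whereas \cite{M1} assumes a smooth ergosurface. The next example has a
smooth ergosurface and is analytic near it. In this subsection
$z=(x,y)\in\R\times\R^2$ are Cartesian coordinates and $s=t+x$. Let $V(r)$
be non-decreasing and smooth in $r$ and in $\eps\ge0$, with $V=r^2-\eps$
for $r\le\frac12$ and $V=1$ for $r\ge1$. Consider
\begin{equation}\label{ks}
g=-V\,ds^2+2\,ds\,dx+|dy|^2 .
\end{equation}
The slices $\Sigma_t$ carry the metric $(2-V)dx^2+|dy|^2$, the lines of
constant $(s,y)$ are null, and the ergoregion is the ball $r<\sqrt\eps$.
Thus P1--P3 hold for small $\eps>0$. The function $e^{-i\omega s}u(z)$
solves \eqref{wave} exactly when $u$ solves the generalized eigenvalue
problem
\begin{equation}\label{pencil}
-(Vu_x)_x-\Delta_yu=\omega\,(-2i\partial_x)u ,
\end{equation}
in which both operators are symmetric and indefinite. For $\omega\neq0$,
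finite energy means $e^{-i\omega x}u\in H^1(\R^3)$.

\begin{Theorem}\label{round}
For small $\eps>0$, the metric \eqref{ks} has no non-zero finite-energy
mode with $\gamma=\Im\omega>0$.
\end{Theorem}

\begin{proof}
Eigenvectors with non-real eigenvalues are neutral for the indefinite form
\cite[\S4.2]{CP}. We need a local version of this fact. Put
$\mathsf e=V|u_x|^2+|\nabla_yu|^2$. Given $r_0\ge1$, let
\[
b=x-\sgn(x)\min\{|x|,(2r_0-r)_+\}.
\]
Then $b=0$ for $r\le r_0$ and $b=x$ for $r\ge2r_0$. Moreover,
$|\nabla(b-x)|\le1$, that is, $|\nabla b|^2\le2b_x$. Test \eqref{pencil}
against $\bar\omega e^{2\gamma b}\bar u$ and take imaginary parts:
\[
\int e^{2\gamma b}\left(\mathsf e
-2\Im(\bar\omega\bar u\,\nabla b\cdot\nabla u)
+2b_x|\omega u|^2\right)dz=0 .
\]
The integrand is non-negative for $r>r_0$. Hence
$\int_{r<r_0}\mathsf e\,dz\le0$.

Next multiply \eqref{pencil} by $-2f\bar u_x$, where $f$ is real, smooth
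and supported in $\{r<r_0\}$, and take real parts. Friedrichs' commutator
lemma justifies this for $u\in H^1_{\rm loc}$. Adding the previous
inequality with a weight $\alpha>0$, we obtain
\begin{gather}
\int_{r<r_0}\left(a|u_x|^2+(\alpha+f_x)|\nabla_yu|^2
-2\Re(\bar u_x\nabla_yf\cdot\nabla_yu)\right)dz\le0,\label{multiplier}\\
a=f(4\gamma+V_x)+(\alpha-f_x)V.\notag
\end{gather}
It suffices to choose $f$ and $\alpha$ so that this quadratic form is
positive definite almost everywhere. Since $r_0$ can be arbitrarily large,
$u$ is then constant, and finite energy forces $u=0$.

Fix a small $\eta>0$. Take $h=\cos^2\vartheta(r)$, where $\vartheta$ is
smooth, vanishes exactly on $[0,\frac14]$, and increases to $\pi/2$ over a
long bounded interval. We can arrange that $r^2h'^2\le\eta\,h(1-h)$. Note
that $V\ge\frac1{20}$ for $r\ge\frac14$.

If $\gamma\ge\sqrt\eps$, take $f=h$ and $\alpha=\eps^{-1/2}$. For
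$r\le\frac14$ the form is diagonal, and
$a=4\gamma+2x+\alpha(r^2-\eps)\ge4\gamma-2\sqrt\eps>0$. For $r\ge\frac14$
the term $4\gamma f$ is non-negative, and the terms containing $\alpha$
dominate the others.

If $\gamma<\sqrt\eps$, take $\alpha=1$ and $f=\tilde xh$, where
$\tilde x=x+2\gamma$. Then $1+f_x\ge\frac12$, so we need
$a>2|\nabla_yf|^2$. For $r\le\frac12$,
\[
a=2\tilde x^2h+(1-h)V-\tilde xh_xV,\qquad
|\tilde xh_x|\le2\sqrt\eta\,(\tilde x^2h+1-h),\qquad
|\nabla_yf|^2\le16\eta\,\tilde x^2h .
\]
For small $\eta$ this gives
$a-2|\nabla_yf|^2\ge c(\tilde x^2h+1-h)$, which is positive almost
everywhere. For $r\ge\frac12$ and $\eps=\gamma=0$, the monotonicity of $V$
and $h$ gives
\[
a-2|\nabla_yf|^2\ge\left(\tfrac14-2\eta\right)\left(1-h(\tfrac12)\right)>0 .
\]
As $h$ has compact support, positivity persists for small $\eps$ and
$\gamma$.
\end{proof}

\begin{Remark}
The identity behind \eqref{multiplier} is an instance of the multiplier
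method of Friedrichs and Morawetz for equations of mixed type. Theorem
\ref{round} concerns finite-energy modes only and, unlike Theorem
\ref{upper}, gives no bound on the growth of general solutions.
\end{Remark}

\begin{Remark}
As in \cite{M1}, no field equation or energy condition is imposed on the
metric. Our examples are special, and we make no claim about generic
metrics or about the rotating stars of \cite{CS,YE,CPCC,Sie}. Theorem
\ref{upper} shows that P1--P3 alone cannot force the energy to grow faster
than $t^2$.
\end{Remark}

\end{document}
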